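\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,lmodern,parskip,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Ncal}{\mathscr{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lh}{\widehat{\lambda}_c}

\title{Sharpness of the subcritical percolation phase\\ for weight-dependent random connection models}
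\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the critical annulus-crossing intensity $\lh$ of a weight-dependent random connection model is either zero or equal to the critical percolation intensity $\lambda_c$. This holds in every dimension and requires no rate of decay for the probability of long edges. It confirms the conjecture that the quantitatively subcritical phase, whenever it exists, is the whole subcritical phase.

\noindent As a consequence, the moment bounds of Jahnel and L\"uchtrath for the Euclidean diameter and the number of points of a typical cluster hold in these models for all $\lambda<\lambda_c$. Moreover, the Poisson--Boolean model has a sharp phase transition for every radius distribution with finite $d$-th moment. For $d\geq2$ we also show that a positive $\lh$ is the threshold for percolation in thick slabs by edges of bounded length.

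\smallskip
\noindent{\footnotesize\textbf{AMS-MSC 2020}: 60K35}
\end{abstract}

\section{Introduction}
Continuum percolation deals with random graphs $\G^\lambda$ whose vertices form a Poisson process of intensity $\lambda$ in $\R^d$. Below the critical intensity $\lambda_c$ all components are finite, but this alone says little about their size. Quantitative results usually start from the stronger property that large annuli are unlikely to be crossed by a path. This property defines a second critical intensity $\lh\leq\lambda_c$, and the phase transition is called \emph{sharp} if the two agree.

The use of annuli goes back to Gou\'er\'e's work on the Boolean model~\cite{Gou}. Jahnel and L\"uchtrath~\cite{JL} carried it over to the \emph{weight-dependent random connection model} of~\cite{GHMM}, which combines heavy-tailed degrees with long edges, and to a dependent generalisation of it. Their main theorem gives $\lh>0$ when the effective decay exponent $\delta_{\mathrm{eff}}$ exceeds two, together with moment bounds for the typical cluster when $\lambda<\lh$. They also exhibit models with $0=\lh<\lambda_c$. Jacob~\cite{Jac} and Jacob, Jahnel and L\"uchtrath~\cite{JJL} then found the exact criterion: with independent edges, $\lh>0$ if and only if a large ball is unlikely to meet an edge as long as its radius. These results leave the interval $(\lh,\lambda_c)$ untouched. Whether $0<\lh<\lambda_c$ can occur is asked in~\cite{JJL}, and Jacob, Kerriou, Linker and M\"orters~\cite{JKLM} record the conjecture that it cannot.

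The conjecture has mainly been studied for the Boolean model. There it is known for bounded radii~\cite{MR}, in the plane~\cite{ATT}, and for radii with a finite moment of order $5d-3$~\cite{DRT}. Dembin and Tassion~\cite{DT} proved it for Pareto radii with finite $d$-th moment, apart from at most countably many exponents. For random connection models, the expected cluster size is known to be finite up to $\lambda_c$ without weights~\cite{Mee}, under bounds that are uniform in the weights~\cite{CL}, and under exponential moment conditions~\cite{CK}. These assumptions exclude power-law degrees.

In this paper we prove the conjecture for every weight-dependent random connection model. Like Dembin and Tassion, we argue by contradiction and construct an infinite cluster by the dynamic renormalisation of Grimmett and Marstrand~\cite{GM}, with vertices of large weight as seeds. Instead of a sharp-threshold inequality we use a dichotomy. Either a long connection has many pivotal vertices and is destroyed by a slight thinning, or it can be reached from a distance and then attracts new seeds. Its proof combines Menshikov's decomposition at pivotal vertices~\cite{Men}, a variant of the van den Berg--Kesten inequality~\cite{BK}, and small deformations of space, which resemble those in continuum Mermin--Wagner arguments~\cite{Ric}. Long edges are controlled by Gou\'er\'e's multi-scale scheme.

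\subsection{Framework}
The vertices of $\G^\lambda$ are the points $\x=(x,u_x)$ of a Poisson process of intensity $\lambda$ on $\R^d\times(0,1)$. We call $x$ the \emph{location} and $u_x$ the \emph{mark} of $\x$. Given the vertices, each pair $\x,\y$ forms an edge independently with probability
\[
\varphi(u_x,u_y,|x-y|^d).
\]
As in~\cite[Section~2]{JJL}, the measurable function $\varphi:(0,1)^2\times(0,\infty)\to[0,1]$ is assumed to be
\begin{enumerate}[(i)]
\item symmetric in the first two arguments and non-increasing in each of the three arguments,
\item integrable.
\end{enumerate}
We write $\P^\lambda$ for the law of $\G^\lambda$. When marked points are \emph{added} to the graph, their edges are drawn by the same rule. Under $\P_o^\lambda$, a point with a uniform mark is added at the origin $o$. If $\C$ is its component, we set $\Mcal=\sup\{|x|^d:\x\in\C\}$ and $\Ncal=\sharp\C$. The open ball with centre $y$ and radius $r$ is $\B(y,r)$, and $\B(r)=\B(o,r)$. The volume of a set $\Lambda$ is $|\Lambda|$.

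\subsection{Main result}
Let $\Theta_\lambda(r)$ be the probability that a path of $\G^\lambda$ joins $\B(r)$ to the complement of $\B(2r)$, and put
\[
\lambda_c=\inf\{\lambda:\P_o^\lambda(\Ncal=\infty)>0\},\qquad
\lh=\inf\Big\{\lambda:\limsup_{r\to\infty}\Theta_\lambda(r)>0\Big\}.
\]
For $d\geq2$, let $\lambda_s$ be the infimum of all $\lambda$ such that, for some $K<\infty$, the vertices in $\R^2\times[-K,K]^{d-2}$ and the edges of length at most $K$ between them contain an infinite component with positive probability. Clearly $\lh\leq\lambda_c\leq\lambda_s$.

Let $L_\lambda(r)$ be the probability that an edge longer than $r$ has an endpoint in $\B(r)$. Thinning shows $L_\lambda\leq L_{k\lambda}\leq k^2L_\lambda$ for $k\geq1$. Hence the condition
\begin{equation}\label{eq:L}\tag{L}
\lim_{r\to\infty}L_\lambda(r)=0
\end{equation}
does not depend on $\lambda$. By~\cite{Jac,JJL} it is equivalent to $\lh>0$.

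\begin{theorem}[Sharpness]\label{thm:main}
Every weight-dependent random connection model satisfies $\lh\in\{0,\lambda_c\}$. More precisely, under~\eqref{eq:L},
\begin{enumerate}[(i)]
\item $\lh=\lambda_c=\lambda_s$ if $d\geq2$, and
\item $\lh=\lambda_c=\infty$ if $d=1$.
\end{enumerate}
\end{theorem}

The usual multi-scale estimates therefore reach all the way to the critical point.

\begin{theorem}[The subcritical phase]\label{thm:tails}
Assume~\eqref{eq:L}.
\begin{enumerate}[(i)]
\item Let $h$ be positive and non-increasing on $[1,\infty)$, with $\inf_r h(2r)/h(r)>0$ and $L_1\leq h$. For every $\lambda<\lambda_c$ there is $C<\infty$ such that, for all $r\geq1$,
\[
\Theta_\lambda(r)+\P_o^\lambda(\Mcal>r^d)+\P_o^\lambda(\Ncal>r^d)\leq Ch(r).
\]
\item If $\lambda_c<\infty$, then $\liminf_{r\to\infty}\Theta_{\lambda_c}(r)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem}~
\begin{enumerate}[(a)]
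\item Covering $\B(r)$ by balls of radius $r/3$ gives $L_\lambda(r)\leq C\Theta_\lambda(r/3)$. So~\eqref{eq:L} is necessary for $\lh>0$, and the bound on $\Theta_\lambda$ has the right order whenever $h$ is comparable to $L_1$.
\item The hypothesis $\delta^-_{\mathrm{eff}}>2$ of~\cite[Theorem~1.1]{JL} gives $\lh>0$. In our framework, the moment bounds of that theorem thus hold for all $\lambda<\lambda_c$.
\item Sharpness fails in the generalised class of~\cite{JL}, where edges may depend on the surrounding vertices. Let $d=2$ and let $\lambda_G$ be the critical intensity of the Gilbert graph of range one. Join $\x$ and $\y$ if $|x-y|^2<1\wedge(\lambda_G/\varrho)$, where $\varrho$ is the asymptotic density of the vertex set. As $\varrho=\lambda$ almost surely, edges are short and disjoint regions are independent. For $\lambda\geq\lambda_G$ the graph is a rescaled critical Gilbert graph, which does not percolate~\cite{ATT}. By Theorem~\ref{thm:tails}(ii), $\lh=\lambda_G<\infty=\lambda_c$.
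\item Monotonicity in the marks belongs to the usual definition of the model, but it is not required in~\cite{JL}. Our proof uses it, and we do not know whether it can be dropped.
\end{enumerate}
\end{remark}

\subsection{Examples}
\paragraph{The Poisson--Boolean model}
Let the radius $\mathsf R$ satisfy $\E\mathsf R^d<\infty$, and write $\mathsf R=\varrho(U)$ with $\varrho$ non-increasing and $U$ uniform. The intersection graph of the balls corresponds to $\varphi(s,t,r)=\1\{r^{1/d}<\varrho(s)+\varrho(t)\}$. The expected number of balls of radius at least $r/100$ that meet $\B(3r)$ is at most $C\lambda\E[\mathsf R^d;\mathsf R\geq r/100]$, which tends to zero. Hence~\eqref{eq:L} holds. In the absence of such balls, an occupied path from $\partial\B(r)$ to $\partial\B(2r)$ yields one of boundedly many translates of the event defining $\Theta_\lambda(r/10)$. So the probability of such a path tends to zero for every $\lambda<\lambda_c$.

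This removes the moment assumption of~\cite{DRT}, as well as the Pareto assumption and the exceptional set of~\cite{DT}. The condition $\E\mathsf R^d<\infty$ is optimal, since otherwise the balls cover $\R^d$. Combined with~\cite[Theorem~2]{GT}, it follows for all $0<\lambda<\lambda_c$ and $s>0$ that the diameter of the occupied component of the origin has a finite $s$-th moment if and only if $\E\mathsf R^{d+s}<\infty$.

\paragraph{The interpolation kernel}
Consider
\[
\varphi(s,t,r)=1\wedge\big((s\wedge t)^\gamma(s\vee t)^{\gamma'}r\big)^{-\delta},\qquad\gamma,\gamma'\geq0.
\]
By~\cite{JL}, $\lh>0$ if $\delta>2$, $\gamma<1-1/\delta$ and $\gamma+\gamma'<1$. Theorem~\ref{thm:main} gives $\lh=\lambda_c$ in this entire region. It contains soft Boolean models ($\gamma'=0$) and geometric inhomogeneous random graphs, also known as scale-free percolation ($\gamma'=\gamma<1/2$). For the latter, the crossing asymptotics and one-arm exponents obtained in~\cite{JKLM} for $\lambda<\lh$ hold for all $\lambda<\lambda_c$.

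\section{Proofs}
We deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:step} in Section~\ref{sec:main} and prove the proposition in Section~\ref{sec:step}. Section~\ref{sec:tails} contains the proof of Theorem~\ref{thm:tails}.

We couple all intensities by giving each vertex a \emph{label} in $(0,\infty)$, so that $\G^\nu$ is induced by the vertices with label at most $\nu$. Events that are increasing in the vertices and edges are positively correlated. This is the \emph{FKG inequality}, obtained by applying Harris' inequality to the edges and then~\cite[Theorem~20.4]{LP} to the vertices. We also use Mecke's equation~\cite[Theorem~4.4]{LP}.

A sequence of vertices \emph{crosses the annulus $(y,r)$} if some consecutive part of it lies in $\B(y,3r)$, has one end in $\B(y,r)$ and has the other end outside $\B(y,2r)$. Define
\begin{align*}
G_u(r)&=\{\text{a path with all marks larger than $u$ crosses }(o,r)\},\qquad G(r)=G_0(r),\\
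F(r)&=\{\text{an edge longer than $r$ has an endpoint in }\B(300r)\}.
\end{align*}
By a covering argument, $\P^\nu(F(r))\leq CL_\nu(r)$.

An \emph{$r$-net} of a sphere is a finite subset at distance less than $r/2$ from each point of the sphere. We repeatedly use the following observation.
\begin{equation}\label{eq:net}
\parbox{0.85\textwidth}{A sequence with steps of length at most $r$ that leads from $\B(s-3r)$ to the complement of $\B(s+3r)$ crosses $(y,r)$ for some $y$ in any given $r$-net of $\partial\B(s)$.}
\end{equation}
Indeed, it comes within $r/2$ of the sphere and so visits some $\B(y,r)$. Its first subsequent point outside $\B(y,2r)$ lies in $\B(y,3r)$.

Fix $1$-nets $Y_1,Y_2,Y_3$ of the centred spheres with radii $125,150,175$, and let $C_1=(\sharp Y_1+\sharp Y_2+\sharp Y_3)^2$. From~\eqref{eq:net} and independence we obtain Gou\'er\'e's inequalities
\begin{equation}\label{eq:gouere}
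\P^\nu(G(100r))\leq C_1\P^\nu(G(r))^2+\P^\nu(F(r)),\qquad
\Theta_\nu(r)\leq\P^\nu(G(r))+\P^\nu(F(r)).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:main}
By Remark~\ref{rem}(a) we may assume~\eqref{eq:L}. Let $d\geq2$ and fix $0<\lambda<\lambda_s$. We choose constants in the following order.
\begin{enumerate}[1.]
\item Take $\beta>1$ with $\lambda\beta^{5+2d}<\lambda_s$. Take $\kappa\in(0,1/10)$ and an integer $m$ with
\begin{equation}\label{eq:constants}
\frac1{1-\kappa}\leq\beta,\qquad 1+\frac{\pi}{\log(1/(2\kappa))}\leq\beta,\qquad 1+\frac{100}m\leq\beta.
\end{equation}
\item Take any $\eps>0$ that is sufficiently small in terms of $d,\kappa,m$.
\item Take $\ell_0$ such that $\P^{\lambda\beta^2}(F(r))\leq\eps/2$ for all $r\geq\ell_0$.
\end{enumerate}
In this section and the next, $C$ denotes constants that depend only on $d$ and $\kappa$.

An \emph{$s$-chain} is a sequence of vertices in which consecutive ones are adjacent or at distance at most $s$. The first lemma is a counting version of~\eqref{eq:gouere}.

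\begin{lemma}\label{lem:multi}
Let $s\geq\ell_0$ and $k\geq1$. Let $E$ be an event determined by the labelled graph $\G^{\lambda\beta^2}$ in $\B(3s)$, with $\P(E)\leq\eps^{2/3}$, and let $E(y)$ be its translate by $y$. With probability at least $1-\eps$, every $s$-chain of $\G^{\lambda\beta^2}$ that crosses $(o,100^ks)$ crosses $2^k$ annuli $(y_j,s)$ with the following properties: none of the events $E(y_j)$ occurs, and the $y_j$ lie in $\B(3\cdot100^ks)$ at mutual distances at least $10s$.
\end{lemma}

\begin{proof}
We take the centres from the finite sets $Z_0=\{o\}$ and $Z_{k+1}=Z_k+100^ks(Y_1\cup Y_2\cup Y_3)$. Let $E_k$ be the event that the assertion fails with centres in $Z_k$. It is determined by the graph in $\B(3r)$, where $r=100^ks$, and $E_0\subset E$.

Outside $F(r)$, a chain that crosses $(o,100r)$ crosses an annulus $(ry,r)$ with $y\in Y_i$ for each $i=1,2,3$, by~\eqref{eq:net}. The three balls $\B(ry,3r)$ are at least $19r$ apart. If two of the three events $E_k(ry)$ do not occur, we obtain $2^{k+1}$ annuli as required. Hence $\P(E_{k+1})\leq C_1\P(E_k)^2+\eps/2$. The claim follows by induction, provided $C_1\eps^{1/3}\leq1/2$.
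\end{proof}

Write $u(\ell)=(\ell_0/\ell)^d$. The vertices with mark at most $u(\ell)$ have spacing of order $\ell$. The next statement says that if deleting about $A^{2d}$ vertices blocks crossings at one scale, then deleting about $A^d$ vertices does so at a larger scale.

\begin{proposition}\label{prop:step}
Let $A$ be a sufficiently large power of $100$. Then, for all $\ell>\ell_0$ and all $\mu\geq\lambda$ with $\mu_1:=\mu(1+1/\log A)\leq\lambda\beta$,
\[
\P^{\mu_1}\big(G_{u(\ell/A^2)}(\ell)\big)\leq\eps\qquad\Longrightarrow\qquad\P^{\mu}\big(G_{u(\ell)}(A\ell)\big)\leq\eps.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $A_0$ be a power of $100$ from which on the proposition applies, with $e^{2/\log A_0}\leq\beta$. Given $r>0$, set $r_0=r$, $\nu_0=\lambda$ and
\[
A_j=A_0^{2^j},\qquad r_{j+1}=r_j/A_j,\qquad\nu_{j+1}=\nu_j(1+1/\log A_j).
\]
Then $\nu_j\leq\lambda\beta$ for all $j$. Consider the inequalities $\P^{\nu_j}(G_{u(r_{j+1})}(r_j))\leq\eps$. For the first $j$ with $r_{j+1}\leq\ell_0$ the inequality is trivial, because no mark exceeds one. For each smaller $j$, the proposition with $A=A_j$ and $\ell=r_{j+1}$ derives the $j$-th inequality from the $(j+1)$-th. With $N=(A_0\ell_0)^d$ we arrive at
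\begin{equation}\label{eq:tight}
\P^\lambda\big(G_{Nr^{-d}}(r)\big)\leq\eps\qquad\text{for all }r>0.
\end{equation}
The vertices with mark at most $Nr^{-d}$ are independent of this event. Requiring that none of them lies in $\B(3r)$ gives, for all $r$,
\[
1-\P^\lambda(G(r))\geq(1-\eps)e^{-\lambda N|\B(3)|}=:c_0>0.
\]

Fix an integer $J$ and let $s=10^{-J-2}r$. Consider a path with edges of length at most $s$ from $\B(2s)$ to the complement of $\B(r/2)$. For each $j=1,\dots,J$ it crosses $(o,10^js)$ within the shell $\B(3\cdot10^js)\setminus\B(10^js/2)$. These shells are disjoint, so such a path exists with probability at most $(1-c_0)^J$.

By~\eqref{eq:L}, with probability tending to one as $r\to\infty$, no edge longer than $s$ has an endpoint in $\B(3r)$. On this event, $G(r)\setminus G_{Nr^{-d}}(r)$ requires a vertex $\x$ in $\B(3r)$ with $u_x\leq Nr^{-d}$, and a path of other vertices as above with $x$ in place of the origin. Mecke's equation and~\eqref{eq:tight} yield
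\[
\limsup_{r\to\infty}\P^\lambda(G(r))\leq\eps+\lambda N|\B(3)|(1-c_0)^J.
\]
Let $J\to\infty$ and then $\eps\to0$. By~\eqref{eq:gouere}, $\Theta_\lambda(r)\to0$. As $\lambda<\lambda_s$ was arbitrary, $\lh\geq\lambda_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $d=1$ and $\lambda>0$. Let $p(r)$ be the probability that no path with edges of length at most $r$ joins $(-\infty,0]$ to $[10r,\infty)$. This event is decreasing and determined by the graph in $[-r,11r]$, and $p(r)\geq e^{-10\lambda r}$. Eight independent translates of it fit into $[0,100r]$, so the FKG inequality gives
\[
p(10r)\geq\big(1-(1-p(r))^8\big)\big(1-\P^\lambda(F(r))\big).
\]
For large $r$ this implies $p(10r)\geq p(r)\wedge\frac12$, whence $p_*=\liminf_r p(r)>0$. It also implies $p_*\geq1-(1-p_*)^8$, so $p_*=1$. Finally, $\Theta_\lambda(10r)\leq2(1-p(r))+\P^\lambda(F(r))\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}\label{sec:step}
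We start with three tools. The first is the van den Berg--Kesten inequality with an additional decreasing weight, proved by the splitting argument of~\cite{BK}.

\begin{lemma}\label{lem:BK}
Let $\omega,\omega'$ be independent Bernoulli$(p)$ subsets of a finite set $V$. Let $\mathcal R$ be a family of pairs $(I,J)$ of disjoint subsets of $V$, and let $\Phi\geq0$ be non-increasing. Then
\[
\E\big[\Phi(\omega)\1\{\exists(I,J)\in\mathcal R:I\subset\omega,\,J\subset\omega\}\big]
\leq\E\big[\Phi(\omega)\1\{\exists(I,J)\in\mathcal R:I\subset\omega',\,J\subset\omega\}\big].
\]
\end{lemma}

\begin{proof}
In the condition on $I$, replace $\omega$ by $\omega'$ one coordinate $v$ at a time. Fix all other coordinates, and let $\Phi_0\geq\Phi_1$ be the values of $\Phi$ for $v\notin\omega$ and $v\in\omega$. Consider the pairs whose requirements away from $v$ are met. If there is none, or if one of them avoids $v$, the replacement changes nothing. Otherwise the expectation before the replacement is $p\Phi_1$. If one of the pairs has $v\in J$, it is at least $p\Phi_1$ afterwards. If all have $v\in I$, it becomes $p(p\Phi_1+(1-p)\Phi_0)\geq p\Phi_1$.
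\end{proof}

For $\sigma\geq1$, let $\G^{\nu,\sigma}$ be the graph of intensity $\nu$ with edge probabilities $\varphi(u_x,u_y,|x-y|^d/\sigma^d)$. It is increasing in $\nu$ and $\sigma$, and it has the law of $\G^{\nu\sigma^d}$ dilated by $\sigma$.

\begin{lemma}\label{lem:deform}
Let $f$ be a bi-Lipschitz bijection of $\R^d$ with Lipschitz constant at most $\beta$ and $|\det Df|\geq1/\tau$ almost everywhere. Apply $f$ to the locations of $\G^{\nu,\sigma}$, with finitely many points added. The result can be coupled as a subgraph of $\G^{\tau\nu,\beta\sigma}$ with the images of these points added.
\end{lemma}

\begin{proof}
The image of the vertex set is a Poisson process of intensity at most $\tau\nu$. Moreover, $|f(x)-f(y)|/(\beta\sigma)\leq|x-y|/\sigma$, and $\varphi$ is non-increasing in the distance.
\end{proof}

The third tool is a form of the sprinkling in~\cite{GM}. Fix $\nu$ and $\sigma$. A \emph{growth step} in a ball $\Lambda$ enlarges a finite set $D$ of marked points as follows. Sample an independent copy of $\G^{\nu,\sigma}$ in $\Lambda$ together with its edges to $D$. Keep each neighbour of $D$ independently with probability $1/m$, and keep all other vertices. Adjoin to $D$ the kept vertices that are joined to $D$ through kept vertices.

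\begin{lemma}\label{lem:sprinkle}
Starting from a deterministic finite set $D_0$, perform growth steps in balls $\Lambda_1,\Lambda_2,\dots$, each chosen as a function of the sets obtained so far. Suppose that no location lies in more than $100$ of the balls. Then the final set $D_\infty$ can be coupled with $\G^{\beta\nu,\sigma}$, with $D_0$ added, so that every point of $D_\infty$ is a vertex joined to $D_0$ by a path in $D_\infty$. This remains true if all neighbours are kept in the first step, or if edges above a fixed length are discarded throughout.
\end{lemma}

\begin{proof}
Give each vertex $\mathbf v$ of $\G^{\beta\nu,\sigma}$ independent uniform variables $\xi_{\mathbf v}(1),\xi_{\mathbf v}(2),\dots$. Locations, marks, labels and these sequences form a Poisson process on a product space. We explore it, listing the points of the growing set as $\x_1,\x_2,\dots$, beginning with $D_0$ and ordering simultaneous discoveries by label. A vertex $\mathbf v\notin\{\x_1,\dots,\x_k\}$ is declared adjacent to $\x_k$ if $\xi_{\mathbf v}(k)$ is at most their edge probability. The variables $\xi_\cdot(k)$ are not inspected before $\x_k$ is determined. After the remaining pairs are decided independently, the graph therefore has the correct law.

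Let $D$ be the current set before step $i$. First reveal the neighbours $\mathbf v$ of $D$ in $\Lambda_i$ whose label lies in $(\nu+(j-1)\nu/m,\,\nu+j\nu/m]$, where $j\leq100$ is the number of balls among $\Lambda_1,\dots,\Lambda_i$ that contain $v$. By~\eqref{eq:constants} these labels are at most $\beta\nu$. Then reveal successively the vertices in $\Lambda_i$ with label at most $\nu$ that are adjacent to a newly found point but not to $D$.

The parts of the product space inspected in this step are disjoint from those inspected earlier. In the first stage the label interval is new at each location. In the second stage we exclude the neighbours of $D$, whereas all earlier inspections of labels at most $\nu$ were confined to neighbours of $D$. By the independence property of the Poisson process, the step has the conditional law of a growth step. To keep all neighbours in the first step, use labels at most $\nu$ in its first stage. The argument applies to arbitrary edge probabilities, including truncated ones.
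\end{proof}

\paragraph{Long paths are visible}
From now on, fix $A,\ell,\mu$ as in Proposition~\ref{prop:step} and assume
\begin{equation}\label{eq:hyp}
\P^{\mu_1}(G_{u'}(\ell))\leq\eps,\qquad\text{where }u=u(\ell),\quad u'=u(\ell/A^2)=A^{2d}u.
\end{equation}
A marked point is \emph{strong} if its mark is at most $u$, and \emph{weak} otherwise. A path is weak if all its vertices are. For an intensity $\nu$ write $\nu'=\nu(1+1/\log A)$, so that $\mu_1=\mu'$ and $\mu_2:=\mu_1'\leq\lambda\beta^2$. Put
\[
n=\lceil\log^3A\rceil,\qquad\eta=\frac1{2n},\qquad q=\big\lfloor\sqrt{\log_{100}A}\big\rfloor,\qquad b=100^q,\qquad t_i=b^i\ell.
\]
Then $t_q\leq A\ell$, and $2^q$ grows faster than any power of $n$. All asymptotic statements below refer to $A\to\infty$ and are uniform in $\ell$ and $\mu$.

\begin{definition}
A path starting at location $z$ is \emph{$t$-far} if its last two vertices are at distance more than $t$ from $z$. A finite set $S$ of marked points in a ball $\Lambda$ is \emph{$(\nu,t)$-visible in $\Lambda$} if the following holds for the location $z$ of some point of $S$. Add $S$ and $(z,u)$ to an independent copy of $\G^\nu$. Then, with probability larger than $\eta$, there is a $t$-far path from $(z,u)$ to $S$ whose interior vertices are weak Poisson points in $\Lambda$.
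\end{definition}

Visibility is a deterministic property of $S$, and it passes to supersets.

\begin{lemma}\label{lem:invisible}
Let $\x,\y$ be weak points in a ball $\Lambda$, added to the graph. Let $\omega_\alpha$ consist of $\x$, $\y$ and the weak vertices of $\G^\alpha$ in $\Lambda$, and let $K_\alpha$ be the event that $\x$ and $\y$ are connected in $\omega_\alpha$. Let $\cI$ be the event that, in $\omega_{\nu'}$, the component of $\x$ is not $(\nu',t)$-visible in $\Lambda$ and no $t$-chain with at most $2n$ steps joins $\x$ to $\y$. Then
\[
\P(\cI\cap K_\nu)\leq(\nu/\nu')^{n/2}\leq e^{-(\log A)^2/4}.
\]
\end{lemma}

\begin{proof}
For $\alpha\in[\nu,\nu']$ put $f(\alpha)=\P(\cI\cap K_\alpha)$. On $K_\alpha$, let $\z_1,\dots,\z_\Pi$ be the vertices other than $\x,\y$ that lie on every path from $\x$ to $\y$ in $\omega_\alpha$, in the order in which they are visited. Set $\z_0=\x$ and $\z_{\Pi+1}=\y$. Call an index $i\in\{0,\dots,\Pi\}$ \emph{long} if no $t$-chain in $\omega_\alpha$ with at most two steps joins $\z_i$ to $\z_{i+1}$. We claim that, for every $i\geq0$,
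\begin{equation}\label{eq:long}
\P(\cI\cap K_\alpha\cap\{\Pi\geq i,\ i\text{ is long}\})\leq\eta f(\alpha).
\end{equation}
On $\cI\cap K_\alpha\cap\{\Pi<n\}$ some $i<n$ is long, so the claim bounds the probability of this event by $n\eta f(\alpha)=f(\alpha)/2$. The unlabelled graph on $\omega_{\nu'}$ determines $\cI$, and given this graph, $\omega_\alpha$ is a site percolation with parameter $\alpha/\nu'$. Russo's formula gives
\[
\alpha f'(\alpha)=\E[\Pi;\cI\cap K_\alpha]\geq nf(\alpha)/2,
\]
and integration proves the lemma.

To prove~\eqref{eq:long}, take $M>\nu'$ and condition on the unlabelled finite graph $H$ on $\omega_M$. Then $\omega=\omega_\alpha$ is a site percolation on $H$ with parameter $\alpha/M$, in which $\x,\y$ are always open. Let $\omega'$ be an independent Bernoulli$(\alpha/M)$ subset of $H\setminus\{\x,\y\}$. The function $\Phi(\omega)=\P(\cI\mid H,\omega)$ is non-increasing, because $\cI$ is decreasing in $\omega_{\nu'}$, and $\omega_{\nu'}$ arises from $\omega$ by opening further vertices independently.

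We decompose according to $\z_i$, as in~\cite{Men}. For $i\geq1$, consider pairs $(\z,D)$ such that $D\ni\x$ is connected in $H$, the vertex $\z$ belongs to its outer boundary $\partial D$, we have $\y\notin D\cup\partial D$, and exactly $i-1$ vertices of $D\setminus\{\x\}$ separate $\x$ from $\z$ in $D\cup\{\z\}$. Put
\[
\mathcal A(\z,D)=\{\omega\cap(D\cup\partial D)=D\cup\{\z\}\},\qquad V=H\setminus(D\cup\partial D\cup\{\y\}).
\]
Then $K_\alpha\cap\{\Pi\geq i\}$ is the disjoint union of the events
\begin{equation}\label{eq:decomp}
\mathcal A(\z,D)\cap\{\z\text{ is joined to }\y\text{ by a path with interior in }\omega\cap V\},
\end{equation}
and $\z_i=\z$ on~\eqref{eq:decomp}. For $i=0$ there is a single term, with $\z=\x$, $V=H\setminus\{\x,\y\}$ and $\mathcal A$ the sure event.

Let $\mathcal R$ consist of the pairs $(I,J)$ of disjoint subsets of $V$ such that $J$ is the interior of a path from $\z$ to $\y$, and $I$ is the interior of a $t$-far path from $\z$ to $J\cup\{\y\}$. Suppose that~\eqref{eq:decomp} occurs and $i$ is long. Then $\z_i$ and $\z_{i+1}$ are not adjacent, and no vertex separates them in $\omega$. By Menger's theorem they are joined by two open paths with disjoint interiors. Both are $t$-far, since $i$ is long. If $\z_{i+1}\neq\y$, extend one of them by an open path from $\z_{i+1}$ to $\y$. The extension meets the two paths only in $\z_{i+1}$, as this vertex separates $\x$ from $\y$. Thus $I\cup J\subset\omega$ for some $(I,J)\in\mathcal R$.

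Apply Lemma~\ref{lem:BK} on $V$, conditionally on $\mathcal A(\z,D)$. On the right-hand side, $J\subset\omega$ still implies~\eqref{eq:decomp}. Summing over $(\z,D)$ and averaging over $H$, we bound the left-hand side of~\eqref{eq:long} by
\[
\P(\cI\cap K_\alpha\cap\{\Pi\geq i\}\cap T),
\]
where $T$ is the event that a $t$-far path with interior in $\omega'$ leads from $\z_i$ to the component of $\x$ in $\omega$.

The sets $\omega'$ and $\omega_{\nu'}$ intersect with probability at most $(\nu')^2|\Lambda|/M$. Given the labelled graph on $\omega_{\nu'}$, the set $\omega'\setminus\omega_{\nu'}$ is a Poisson process of weak points in $\Lambda$ with intensity at most $\nu'$, and its edges are drawn independently by the usual rule. The vertex $\z_i$ lies in the component of $\x$ and has mark larger than $u$. On $\cI$, the conditional probability that $T$ is realised within $\omega'\setminus\omega_{\nu'}$ is therefore at most $\eta$, by monotonicity in the marks. Letting $M\to\infty$ proves~\eqref{eq:long}.
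\end{proof}

Assumption~\eqref{eq:hyp} allows us to take a union bound over few pairs $\x,\y$.

\begin{lemma}\label{lem:piece}
Let $\nu\in\{\mu,\mu_1\}$, and let $t<s$ be two of the scales $t_0,\dots,t_q$. Let $E$ be the event that a weak path of $\G^\nu$ in $\B(3s)$ crosses $(o,s)$, while its component among the weak vertices of $\G^{\nu'}$ in $\B(3s)$ is not $(\nu',t)$-visible in $\B(3s)$. Then $\P(E)\leq\eps^{2/3}$.
\end{lemma}

\begin{proof}
Let $r=s/100$. Outside an event of probability at most $C\eps$, the following hold.
\begin{enumerate}[(a)]
\item $F(r)$ does not occur in $\G^{\lambda\beta^2}$.
\item No annulus $(rw,r)$ with $w\in Y_1\cup Y_3$ is crossed by a path of $\G^{\mu_1}$ with all marks larger than $u'$.
\item No annulus $(rw,r)$ with $w\in Y_2$ is crossed by a $t$-chain of $\G^{\lambda\beta^2}$ with at most $2n$ steps.
\end{enumerate}
For~(b), apply Lemma~\ref{lem:multi} at scale $\ell$ to the event in~\eqref{eq:hyp}. For~(c), apply it at scale $t$ to the empty event, and use $2^{q-1}>2n$.

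Suppose that $E$ occurs as well. By~\eqref{eq:net}, (a) and~(b), the path contains vertices $\x,\y$ with marks at most $u'$, $|x|<128r$ and $|y|>172r$. By~\eqref{eq:net}, (a) and~(c), every $t$-chain between them in $\B(3s)$ has more than $2n$ steps. So $\cI\cap K_\nu$ occurs for this pair, with $\Lambda=\B(3s)$. By Mecke's equation and Lemma~\ref{lem:invisible}, the expected number of such pairs is at most
\[
\big(\nu u'|\B(3s)|\big)^2e^{-(\log A)^2/4}\leq C(\lambda\beta\ell_0^d)^2A^{6d}e^{-(\log A)^2/4}=o(1).
\]
Hence $\P(E)\leq C\eps+o(1)\leq\eps^{2/3}$.
\end{proof}

\paragraph{Seeds}
Suppose, for a contradiction, that
\begin{equation}\label{eq:contra}
\P^\mu(G_u(A\ell))>\eps.
\end{equation}
Let $a(r)$ be the probability that $(o,u)$, added to the weak vertices of $\G^{\mu_1}$, is connected to the complement of $\B(r)$. Then $a(t_{q-2})>\eta$. Otherwise no set would be $(\mu_1,t_{q-2})$-visible. Lemma~\ref{lem:piece} would then give $\P^\mu(G_u(t_{q-1}))\leq\eps^{2/3}$, and Lemma~\ref{lem:multi} applied to this event would contradict~\eqref{eq:contra}.

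The function $a$ is non-increasing, and $\eta^{1/\lfloor(q-2)/3\rfloor}\to1$. By the pigeonhole principle there is $i\leq q-5$ with
\begin{equation}\label{eq:plateau}
a(t_i)>\eta\qquad\text{and}\qquad a(t_{i+3})\geq(1-o(1))\,a(t_i).
\end{equation}
Fix this $i$ and set
\[
t=t_{i+1},\qquad\rho=t_{i+2},\qquad R=10\rho/\kappa,\qquad W=\big\lceil\log(1/\eps)/a(t_i)\big\rceil.
\]
Then $W=O(n)$ and $3R\leq t_{i+3}$. A \emph{$k$-seed at $y$} is a set of $k$ strong points in $\B(y,\kappa R)$ at mutual distances at least $2t$.

\begin{lemma}\label{lem:escape}
Add any $W$-seed $D$ at $o$ to $\G^{\mu_1}$. With probability at least $1-2\eps$, a weak path leads from a neighbour of $D$ in $\B(R/2)$ to the complement of $\B(2R)$.
\end{lemma}

\begin{proof}
Raise all marks below $u$ to $u$, both in $D$ and in $\G^{\mu_1}$. This only removes edges. In this proof an edge is \emph{long} if its length exceeds $t/2$. Let $\Delta$ be the expected number of long edges at an added point of mark $u$. This is the largest value over all marks.

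We first bound the density of long edges. A long edge with one endpoint in $\B(t/4)$ has the other outside. Since $t\geq b\ell$, this ball contains a vertex of mark $u$ with probability at least $1/2$. Therefore $\frac12(1-e^{-\Delta})\leq\P(F(t/2))\leq\frac14$, and so $\Delta\leq1$. Let $X$ count the long edges with an endpoint in $\B(t/4)$. Two such edges are disjoint, share their inner endpoint, share their outer endpoint, or coincide. Mecke's equation thus gives $\E X^2\leq(\E X)^2+3\E X$. Consequently
\[
\frac14\geq\P(X>0)\geq\frac{\E X}{\E X+3},
\]
that is, $\E X\leq1$. It follows that the expected number of long edges with an endpoint in $\B(t_i)$ is at most $(4/b)^d$. It also follows that $\mu_1u|\B(t/4)|\Delta\leq1$, so $\Delta=O(b^{-d})$.

For $\x\in D$, let $H_{\x}$ be the event that $\x$ is connected to the complement of $\B(x,t_i)$ by weak vertices in $\B(x,t)$. These events are independent, and the previous bounds give $\P(H_{\x})\geq a(t_i)-O(b^{-d})$. So the probability that none of them occurs is at most $\eps+o(1)$. The probability that, for some $\x$, the event $H_{\x}$ occurs but weak vertices do not connect $\x$ to the complement of $\B(x,t_{i+3})$ is at most
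\[
W\big(a(t_i)-a(t_{i+3})\big)=o(1),
\]
by~\eqref{eq:plateau}. Finally, $D$ is incident to a long edge with probability at most $W\Delta=o(1)$.
\end{proof}

The \emph{cluster} of a set $D$ is the union of the components of its points.

\begin{lemma}\label{lem:reproduce}
Add any $W$-seed $D$ at $o$ to the restriction of $\G^{\lambda\beta^4,\beta^2}$ to $\B(2R)$, and let $|y|=R$. With probability at least $1-10^{-m}$, the cluster of $D$ contains an $mW$-seed at $y$.
\end{lemma}

\begin{proof}
\emph{Step 1: many visible pieces.} Let $Y$ be a $\rho$-net of $\partial\B(R)$ with $\sharp Y\leq C$. With probability at least $1-C\eps$, the path of Lemma~\ref{lem:escape} exists and no edge of $\G^{\mu_1}$ longer than $\rho$ has an endpoint in $\B(2R)$. By~\eqref{eq:net}, the path then crosses $(w,\rho)$ for some $w\in Y$ before leaving $\B(2R)$. Around each point of $Y$, apply Lemma~\ref{lem:multi} with $s=t$ and $k=q$ to the event of Lemma~\ref{lem:piece} for $\nu=\mu_1$ and the scales $\ell<t$. We find that, with probability at least $1-C\eps$, the cluster $\C$ of $D$ in $\G^{\mu_2}$ restricted to $\B(2R)$ has the following property.
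\begin{equation}\label{eq:V}
\parbox{0.85\textwidth}{For some $w\in Y$ there are $2^q$ points $y_j\in\B(w,3\rho)$, at mutual distances at least $10t$, such that $\C\cap\B(y_j,3t)$ is $(\mu_2,\ell)$-visible in $\B(y_j,3t)$ for each $j$.}
\end{equation}
This property passes to supersets. So the same bound holds for the cluster of $D$ in $\G^{\lambda\beta^3,\beta}$ restricted to $\B(2R)$, which we call $\C$ from now on.

\emph{Step 2: visible pieces attract strong vertices.} Fix $\C$ satisfying~\eqref{eq:V}, and apply to it a growth step in $\B(2R)$ with parameters $(\lambda\beta^3,\beta)$. Let $z$ be a location from which the $j$-th piece is visible. For $|v|<\kappa\ell$ define
\[
f(x)=x+\big(1-|x-z|/\ell\big)_+\,v.
\]
This is the identity plus a $\kappa$-Lipschitz map whose derivative has rank at most one. It is thus a bi-Lipschitz bijection with Lipschitz constant at most $1+\kappa\leq\beta$ and Jacobian at least $1-\kappa\geq1/\beta$. It sends $z$ to $z+v$ and fixes every point outside $\B(z,\ell)$, including the endpoints of $\ell$-far paths. By Lemma~\ref{lem:deform}, a strong point added at $z+v$ is joined to $\C$ by weak vertices of $\G^{\lambda\beta^3,\beta}$ in $\B(y_j,4t)$ with probability larger than $\eta$.

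The strong vertices sampled in the growth step are independent of the weak ones. One of them lies in $\B(z,\kappa\ell)$ with probability at least $c=1-e^{-\lambda|\B(\kappa\ell_0)|}$. So, with probability at least $c\eta$, a path of new vertices in $\B(y_j,4t)$ leads from a strong vertex to a neighbour of $\C$. If we stop it at the first such neighbour, it is kept with probability $1/m$.

The balls $\B(y_j,4t)$ lie in $\B(w,\kappa R)$ and are at least $2t$ apart. The number of them in which a strong vertex is adjoined therefore dominates a binomial variable with parameters $2^q$ and $c\eta/m$. It is at least $mW$ with probability $1-o(1)$.

Let $S(w)$ be the event that the cluster of $D$ in $\B(2R)$ contains an $mW$-seed at $w$. The set $\C$ arises from $D$ by a growth step in which all neighbours are kept. By Lemma~\ref{lem:sprinkle}, $\bigcup_{w\in Y}S(w)$ has probability at least $1-C\eps$ in $\G^{\lambda\beta^4,\beta}$. The events $S(w)$ are increasing. By the FKG inequality and the choice of $\eps$, one of them fails with probability at most
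\[
(C\eps)^{1/\sharp Y}\leq10^{-m}.
\]
Fix this $w$.

\emph{Step 3: turning $w$ into $y$.} Let $O_\vartheta$ be the rotation by the angle $\vartheta$ in a plane through $o,w,y$, oriented so that $O_{\vartheta_0}w=y$ for some $\vartheta_0\in[0,\pi]$. Let $\vartheta(r)$ equal $0$ for $r\leq\kappa R$, equal $\vartheta_0$ for $r\geq R/2$, and be affine in $\log r$ in between. The map $x\mapsto O_{\vartheta(|x|)}x$ is bi-Lipschitz and rotates each centred sphere, so it preserves volume and $\B(2R)$. Its Lipschitz constant is at most $1+\sup_r r|\vartheta'(r)|\leq\beta$, by~\eqref{eq:constants}. It fixes $D$ and maps $\B(w,\kappa R)$ isometrically onto $\B(y,\kappa R)$. By Lemma~\ref{lem:deform}, $S(y)$ is at least as likely in $\G^{\lambda\beta^4,\beta^2}$ as $S(w)$ is in $\G^{\lambda\beta^4,\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We show that~\eqref{eq:hyp} and~\eqref{eq:contra} produce an infinite cluster. All growth steps now have parameters $(\lambda\beta^4,\beta^2)$, and edges longer than $4R$ are discarded. This does not affect the graph within a ball of radius $2R$.

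Let $D$ be any finite set containing a $W$-seed at $x$, and let $|y-x|=R$. We claim that after a growth step in $\B(x,2R)$, the set contains a $W$-seed at $y$ with probability at least $9/10$. Colour the sampled neighbours of $D$ independently and uniformly with $m$ colours. Say that a colour \emph{succeeds} if keeping only the neighbours of that colour adjoins a $W$-seed at $y$. By Lemma~\ref{lem:reproduce}, with probability at least $1-10^{-m}$ the sampled graph contains an $mW$-seed at $y$ whose points are all connected to $D$. Each of these points is joined to $D$ by a path containing exactly one sampled neighbour of $D$. In this case some colour succeeds, by the pigeonhole principle. Given the graph on the sampled non-neighbours of $D$, the colours fail independently with a common probability $p$. Hence $(\E p)^m\leq\E p^m\leq10^{-m}$, which proves the claim.

Now explore the lattice $R\Z^2\times\{0\}^{d-2}$. Start with a deterministic $W$-seed $D_0$ at $o$, which exists because $\kappa R/t=10b\geq2W$, and declare $o$ occupied. As long as an untested site $y$ has an occupied neighbour $x$, choose such a pair by a fixed rule and perform a growth step in $\B(x,2R)$. Declare $y$ tested, and declare it occupied if the current set contains a $W$-seed at $y$. Given the past, each test succeeds with probability at least $9/10$. The occupied set therefore dominates the cluster of the origin in site percolation on $\Z^2$ with parameter $9/10$, see~\cite[Lemma~1]{GM}. So it is infinite with positive probability.

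Each site is used as a centre at most four times, and each location lies in at most $25$ of the balls $\B(x,2R)$. By Lemma~\ref{lem:sprinkle}, with positive probability $D_0$ has an infinite cluster in $\G^{\lambda\beta^5,\beta^2}$ that lies in $\R^2\times[-2R,2R]^{d-2}$ and uses only edges of length at most $4R$. Only finitely many such edges meet $D_0$, so an infinite component remains when $D_0$ is removed. Rescaling gives $\lambda\beta^{5+2d}\geq\lambda_s$, contrary to the choice of $\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tails}}\label{sec:tails}
With Theorem~\ref{thm:main} at hand, we can argue as in~\cite{Gou,JL}. Constants may now depend on $\lambda$ and $h$.

For Part~(i), let $\lambda<\lambda_c$ and $g(r)=\P^\lambda(G(r))$. Theorem~\ref{thm:main} gives $g(r)\to0$. We also have $\P^\lambda(F(r))\leq Ch(r)$ and $h(100r)\geq ch(r)$. For large $r$, inequality~\eqref{eq:gouere} therefore yields
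\[
\frac{g(100r)}{h(100r)}\leq\frac12\,\frac{g(r)}{h(r)}+C.
\]
So $g/h$ is bounded, and $\Theta_\lambda\leq Ch$.

Let $e(r)$ be the $\P_o^\lambda$-probability that the origin has an edge longer than $r$. Picking a uniform vertex in $\B(r/2)$, if there is one, shows $(1-e^{-\lambda|\B(r/2)|})\,e(r)\leq L_\lambda(r)$. Thus
\[
\P_o^\lambda\big(\Mcal>(2r)^d\big)\leq e(r)+\Theta_\lambda(r)\leq Ch(r).
\]
If $\Ncal>r^d$, then either $\Mcal\geq(cr)^d$ or $\B(cr)$ contains more than $r^d-1$ Poisson points. For small $c>0$, the second event has probability exponentially small in $r^d$. Since $h$ decays at most polynomially, Part~(i) follows.

For Part~(ii), suppose that the limit inferior is zero. Choose $r$ such that $\P^{\lambda_c}(G(r))<1/(4C_1)$ and $\P^{\lambda_c+1}(F(s))\leq1/(8C_1)$ for all $s\geq r$. As $G(r)$ depends on a bounded region, the first inequality persists for some $\lambda\in(\lambda_c,\lambda_c+1)$. By~\eqref{eq:gouere}, the numbers $g_k=\P^\lambda(G(100^kr))$ stay below $1/(4C_1)$ and satisfy $g_{k+1}\leq g_k/4+\P^\lambda(F(100^kr))$. Hence $\Theta_\lambda(100^kr)\to0$. This rules out an infinite component and contradicts $\lambda>\lambda_c$.\qed

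\end{document}
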